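\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]

\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\vc}[1]{{\bf #1}}
\newcommand{\vu}{\vc{u}}
\newcommand{\vm}{\vc{m}}
\newcommand{\tn}[1]{\mathbb{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Div}{{\rm div}_x}
\newcommand{\DIV}{{\rm div}_{t,x}}
\newcommand{\Grad}{\nabla_x}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dt}{\,{\rm d}t}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\co}{{\rm co}\,}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\dist}{{\rm dist}}
\newcommand{\inte}{{\rm int}\,}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
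\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sS}{\mathsf{S}}

\title{On the global existence of bounded entropy solutions\\ to the equations of a compressible perfect gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the complete Euler system for a perfect monoatomic gas on the three-dimensional torus. We prove that all piecewise smooth initial data whose jumps do not vanish give rise to infinitely many global-in-time entropy solutions, bounded and bounded away from vacuum. There is no restriction on the size of the data or on the type of the jumps, and every non-constant piecewise constant datum on a polyhedral partition is covered. The proof rests on a continuation principle: a bounded entropy solution that produces any entropy at all, on however short a time interval, shares its initial data with infinitely many global bounded entropy solutions.
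\end{abstract}

\section{Introduction}
\label{i}

Smooth flows of an inviscid gas develop shocks, and the traditional class in which to continue them is that of \emph{bounded entropy solutions}. These conserve mass, momentum and energy locally, and obey the Second law of thermodynamics. In one space dimension, their global existence for data of small variation goes back to Glimm \cite{Gl}. Nothing comparable is known in several dimensions. Shock fronts have been constructed for a short time, under stability and compatibility conditions, by Majda \cite{Ma1}. There is no general existence theorem even for piecewise constant data, such as the multidimensional Riemann data of Zhang and Zheng \cite{ZZ}. Existence for general data is the first open problem in the recent survey of Feireisl \cite{Fe}.

The method of \emph{convex integration}, brought to fluid dynamics by De Lellis and Sz\'ekelyhidi \cite{DS1}, \cite{DS2}, produces solutions without any compactness. Chiodaroli, Feireisl and Kreml \cite{CFK} used it to construct global bounded weak solutions for a heat conducting monoatomic gas with arbitrary smooth data. Those solutions violate the First law of thermodynamics. Conservation of the total energy is obtained in \cite{CFK} only for an initial velocity that is itself an output of the construction. This leaves the question whether both laws can be satisfied, for all times, starting from \emph{prescribed} data.

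We address this question for the same gas without heat conduction, that is, for the \emph{complete Euler system}
\begin{align}
\partial_t \vr + \Div (\vr \vu) &= 0, \label{i1}\\
\partial_t (\vr \vu) + \Div (\vr \vu \otimes \vu) + \Grad p &= 0, \label{i2}\\
\partial_t E + \Div \big( (E + p) \vu \big) &= 0, \label{i3}\\
\partial_t (\vr s) + \Div (\vr s \vu) &\geq 0 \label{i4}
\end{align}
on the flat torus $\Omega = \R^3/\mathbb{Z}^3$. Here $\vr$ is the density, $\vu$ the velocity, $\vt$ the temperature, and
\begin{equation} \label{i5}
p = \vr \vt, \qquad E = \frac12 \vr |\vu|^2 + \frac32 p, \qquad s = \log \frac{\vt^{3/2}}{\vr}.
\end{equation}

The closest earlier results are of three kinds. The first concerns planar data. Chiodaroli, De Lellis and Kreml \cite{CDK} found Riemann data for the isentropic system with infinitely many bounded entropy solutions; see \cite{CKMS} for smooth data. Klingenberg, Kreml, M\'acha and Markfelder \cite{KKMM} showed that a planar Riemann problem for (\ref{i1}--\ref{i4}) is ill posed whenever its standard solution contains a shock. The second kind concerns dense sets of data. For the isentropic system, global solutions were obtained by Chen, Vasseur and Yu \cite{CVY} with the total energy inequality, and by Boutros and Markfelder \cite{BM} with the local one. For (\ref{i1}--\ref{i4}) there is a local-in-time result of Chiodaroli and Feireisl \cite{CF}. Thirdly, Demmel and Wiedemann \cite{DW} have recently solved the incompressible Euler system for all data in $L^2$. Their solutions need not be bounded, and are subject only to an inequality for the total energy.

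We prove two theorems. The first one (Theorem \ref{T1}) is a continuation principle. If a bounded entropy solution exists on some time interval and (\ref{i4}) is not an equality, then the same data admit infinitely many bounded entropy solutions on $[0,\infty)$. No regularity, symmetry or smallness is assumed. The second one (Theorem \ref{T2}) gives \emph{global bounded entropy solutions for all piecewise smooth data with non-vanishing jumps}. The surfaces of discontinuity may be curved, and may meet along edges and at vertices.

The main idea is to postpone the production of entropy. The entropy that has not yet been produced is a reserve that can be transported at any prescribed finite speed, and convex integration is possible wherever the reserve is positive. We spread it over the whole torus before the given solution ceases to exist. From then on only the total entropy has to be controlled. The delicate point is to keep the solutions uniformly bounded at the front, where the reserve tends to zero.

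Several tools are borrowed. The Baire category scheme is that of \cite{DS1}, \cite{DS2}. The energy flux is treated as an unknown, as by Gebhard and Kolumb\'an \cite{GK} and Markfelder \cite{Mar}. Global subsolutions were obtained by mollifying generalized solutions in \cite{SW}, \cite{CVY}, \cite{BM}, and the use of a deficit to pay for a regularization appears in \cite{DW}.

Section \ref{w} fixes the notion of solution. The continuation principle is proved in Section \ref{s}, and piecewise smooth data are treated in Section \ref{d}. Section \ref{c} discusses the limits of the results.

\section{Entropy solutions}
\label{w}

We write $U = [\vr, \vu, p]$ for the state of the gas. Consider vectors
\[
Z = [Y,V] \in \R^{17}, \qquad Y = [\vr, \vm, \tn{M}, \vc{F}] \in \R \times \R^3 \times \R^{3\times 3}_{\rm sym} \times \R^3, \qquad V = [S, \vc{G}] \in \R \times \R^3,
\]
and the linear system
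\begin{gather}
\partial_t \vr + \Div \vm = 0, \qquad \partial_t \vm + \Div \tn{M} = 0, \qquad \partial_t E + \Div \vc{F} = 0, \quad E = \tfrac12 \tr \tn{M}, \label{w1}\\
\sigma = \partial_t S + \Div \vc{G} \geq 0. \label{w2}
\end{gather}
The Euler system is (\ref{w1}), (\ref{w2}) for
\[
Z(U) = [Y(U), V(U)] = \big[ \vr,\ \vr \vu,\ \vr \vu \otimes \vu + p \tn{I},\ (E+p) \vu,\ \vr s,\ \vr s \vu \big].
\]
A relation $\partial_t a + \Div \vc{b} = 0$ (or $\geq 0$) with initial value $a_0$ means that
\[
\int_0^T \!\! \int_\Omega ( a \partial_t \varphi + \vc{b} \cdot \Grad \varphi ) \dx \dt + \int_\Omega a_0 \varphi(0,\cdot) \dx = 0 \quad (\mbox{or} \leq 0)
\]
for all non-negative $\varphi \in C_c^\infty([0,T) \times \Omega)$. We say that $Z$ has the \emph{initial data} $U_0$ if the initial values of $\vr, \vm, E, S$ are those of $Z(U_0)$. For $M \geq 1$ we set
\[
\cK_M = \big\{ Z(U) \ \big| \ 1/M \leq \vr \leq M, \ 1/M \leq p \leq M, \ |\vu| \leq M \big\}.
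\]

Let $0 < T \leq \infty$. A measurable function $U$ is a \emph{bounded entropy solution} on $[0,T)$ with the initial data $U_0$ if:
\begin{itemize}
\item there is $M$ such that $Z(U) \in \cK_M$ a.e. in $(0,T) \times \Omega$;
\item $Z(U)$ satisfies (\ref{w1}), (\ref{w2}) with the initial data $U_0$.
\end{itemize}
The non-negative measure $\sigma$ on $(0,T) \times \Omega$ is its \emph{entropy production}. If $T = \infty$, the bound is uniform in time.

Throughout, $\eta_\ell$ is the standard radial mollifier, in $\R^4$, $\R^3$ or $\R$, supported in the ball of radius $\ell$. By Newton's theorem,
\begin{equation} \label{w3}
f * \eta_\ell - f = {\rm div} (\vc{k}_\ell * f), \qquad {\rm supp}\, \vc{k}_\ell \subset \{ |z| \leq \ell \}, \qquad \| \vc{k}_\ell \|_{L^1} \leq C \ell,
\end{equation}
where $\vc{k}_\ell = \nabla \Delta^{-1} (\eta_\ell - \delta_0)$.

\section{Production of entropy is enough}
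\label{s}

\begin{Theorem} \label{T1}
Let $U$ be a bounded entropy solution on $[0,T)$ with initial data $U_0$ and entropy production $\sigma$. Suppose that
\[
\sigma \big( (\tau, T) \times \Omega \big) > 0 \quad \mbox{for some } \tau \in [0,T).
\]
Then there are infinitely many bounded entropy solutions on $[0,\infty)$ with the initial data $U_0$. They coincide with $U$ for $t \leq \tau$, and their restrictions to $(0,T) \times \Omega$ are pairwise different.
\end{Theorem}

\begin{Remark}
In particular, a bounded entropy solution can be unique only if it satisfies (\ref{i4}) with equality. One shock, however weak or short-lived, implies both non-uniqueness and global existence.
\end{Remark}

\subsection{Subsolutions}

For $1/M \leq q \leq M$, let $\cK_{M,q}$ be the part of $\cK_M$ where $p = q$. Consider the bounded open set
\[
\cU_M = \bigcup_{1/M \leq q \leq M} \inte \co \cK_{M,q} \subset \R^{17}.
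\]
A solution $Z$ of (\ref{w1}), (\ref{w2}) on $[0,T)$ is a \emph{subsolution} with \emph{turbulent zone} $\cO$ if $\cO \subset (0,T) \times \Omega$ is open and non-empty, and there is $M$ such that:
\begin{itemize}
\item $Z \in \cK_M$ a.e. outside $\cO$;
\item every point of $\cO$ has a neighborhood in which $Z$ takes values in a compact convex subset of $\cU_M$.
\end{itemize}
Subsolutions are not required to be continuous.

\begin{Proposition} \label{P1}
Let $Z$ be a subsolution with initial data $U_0$ and turbulent zone $\cO$.

{\rm (i)} There is a subsolution with the same data and the same zone that equals $Z$ outside $\cO$ and is continuous in $\cO$.

{\rm (ii)} Let $\cO' \subset \cO$ be open and non-empty. There are infinitely many bounded entropy solutions $U$ with the data $U_0$, pairwise different in $\cO'$, such that $Z(U) = Z$ outside $\cO$. If $\sigma(\cO) > 0$ for $Z$, then their entropy production is not zero.
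\end{Proposition}

To recognize subsolutions, we introduce
\[
\sS(\vr,p) = \frac32 \vr \log \frac{p}{\vr} - \vr \log \vr, \qquad \tn{P} = \tn{M} - \frac{\vm \otimes \vm}{\vr}, \qquad \cS(Y) = \sS \big( \vr, \lambda_{\min} [\tn{P}] \big).
\]
We call $Y$ \emph{positive} if $\vr > 0$ and $\tn{P} > 0$. The function $\lambda_{\min}[\tn{P}]$ is concave in $Y$, while $\sS$ is concave, and increasing in $p$. Hence the positive $Y$ form a convex set on which $\cS$ is concave, and
\[
\cV = \{ Z \ | \ Y \mbox{ is positive}, \ S < \cS(Y) \}
\]
is open and convex. It contains every $\cU_M$. We also need the cones
\[
\cD_M = \big\{ [0,0,0,\vc{F},-h,\vc{G}] \ \big| \ h \geq 0, \ |\vc{F}| \leq M h, \ |\vc{G}| \leq M h \big\}.
\]
The number $h$ is the reserve mentioned in the introduction.

\begin{Proposition} \label{P2}
{\rm (i)} Every compact subset of $\cV$ is contained in some $\cU_M$.

{\rm (ii)} For every $M$ there is $M'$ such that $Z + D \in \cU_{M'}$ whenever $Z \in \co \cK_M$ and $D \in \cD_M$, $0 < h \leq M$.
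\end{Proposition}

\noindent The point of (ii) is that $M'$ stays bounded as $h \to 0$.

\begin{Proposition} \label{P3}
Let $Z$ be a subsolution on $[0,T_1)$ whose turbulent zone $\cO$ contains $(T_0,T_1) \times \Omega$ for some $T_0 < T_1$. Then there is a subsolution on $[0,\infty)$ with the same data and with the zone $\cO \cup \big( (T_0,\infty) \times \Omega \big)$, which equals $Z$ outside this zone.
\end{Proposition}

We first deduce the theorem. The three propositions are proved afterwards.

\subsection{Proof of Theorem \ref{T1}}

Choose $\tau < t_0 < t_1 < T_0 < T_1 < T$ and $\psi \in C_c^\infty(t_0,t_1)$, $0 \leq \psi \leq 1$, with $\psi \sigma \neq 0$. Fix a constant $C$ such that $\vr s + C \geq 1 + |\vr s \vu|$, and put
\[
V_\ell = [\vr s + C, \vr s \vu] * \eta_\ell, \qquad \sigma_\ell = \DIV V_\ell = \sigma * \eta_\ell \geq 0 \quad \mbox{in } [t_0,T_1] \times \Omega.
\]
The problem
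\[
V_\ell \cdot \nabla_{t,x} \chi_\ell = (\psi - \chi_\ell) \sigma_\ell, \qquad \chi_\ell(t_0,\cdot) = 0,
\]
is solved by characteristics. Its solution satisfies $0 \leq \chi_\ell \leq 1$ and $\DIV (\chi_\ell V_\ell) = \psi \sigma_\ell$. We extend $\chi_\ell V_\ell$ by zero to $t < t_0$ and take a weak-$*$ limit $[h_0, \vc{J}_0]$ as $\ell \to 0$. This is a bounded field, vanishing for $t < t_0$, with
\[
|\vc{J}_0| \leq h_0, \qquad \partial_t h_0 + \Div \vc{J}_0 = \psi \sigma \quad \mbox{in } (0,T_1) \times \Omega.
\]
In particular, $h_0$ is not identically zero for $t < t_1$.

Next we spread the reserve. Take $\Lambda \geq 1$ with $\Lambda (T_0 - t_1) > 1$. Let $B_\Lambda$ be the ball $|\vc{v}| < \Lambda$, and set
\[
[h_1, \vc{J}_1](t,x) = \frac{1}{|B_\Lambda|} \int_{B_\Lambda} \int_0^t [1,\vc{v}] \, e^{-t'} h_0 \big( t', x - (t-t') \vc{v} \big) \dd t' \dd \vc{v}.
\]
Then $\partial_t h_1 + \Div \vc{J}_1 = e^{-t} h_0$. Thus the bounded field $[h,\vc{J}] = e^{-t} [h_0,\vc{J}_0] + [h_1,\vc{J}_1]$ satisfies
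\[
|\vc{J}| \leq \Lambda h, \qquad \partial_t h + \Div \vc{J} = e^{-t} \psi \sigma \leq \sigma .
\]
The function $h_1$ is continuous, being the convolution of a bounded function with an integrable kernel. It is positive at a point exactly when $h_0$ is not a.e. zero in the backward cone of speed $\Lambda$ with that vertex. Therefore $\cO = \{ h_1 > 0 \}$ is open, lies in $\{ t > t_0 \}$, and contains $(T_0,T_1) \times \Omega$. It also contains every Lebesgue point of $h_0$ at which $h_0 > 0$, so that $[h,\vc{J}] = 0$ a.e. outside $\cO$.

It follows that
\[
Z = Z(U) - [0,0,0,0,h,\vc{J}]
\]
solves (\ref{w1}), (\ref{w2}) on $[0,T_1)$ with the data $U_0$. Near any point of $\cO$ it takes values in a compact convex set of the form $\co \cK_M + \{ D \in \cD_M \ | \ \delta \leq h \leq M \}$, where $\delta > 0$ depends on the point and $M$ does not. By Proposition \ref{P2}(ii), $Z$ is a subsolution with the zone $\cO$. We extend it by Proposition \ref{P3} and apply Proposition \ref{P1}(ii) with $\cO' = (T_0,T_1) \times \Omega$. \qed

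\subsection{Proof of Proposition \ref{P1}}

Write (\ref{w1}), (\ref{w2}) as $\cL(\partial) Z = [0,\sigma]$, where $\cL$ is a first order operator with six rows. Its symbol $\cL(\zeta)$ is surjective for $\zeta = [\zeta_0,\zeta'] \neq 0$. Indeed, a vector $[a,\vc{b},c,e]$ in the kernel of the transpose satisfies $e \zeta = 0$ and
\[
\zeta_0 a = 0, \quad a \zeta' + \zeta_0 \vc{b} = 0, \quad \zeta' \otimes \vc{b} + \vc{b} \otimes \zeta' + \zeta_0 c \tn{I} = 0, \quad c \zeta' = 0,
\]
and so vanishes. Following Rai\c{t}\u{a} \cite{Ra}, we set
\[
P = \det (\cL \cL^T), \qquad \cB = P \, {\rm Id} - \cL^T {\rm adj} (\cL \cL^T) \cL .
\]
Both are homogeneous polynomials of degree $12$. Moreover, $P$ is elliptic, $\cL \cB = 0$, and $\cB(\zeta) W = P(\zeta) W$ for $W \in \ker \cL(\zeta)$.

\subsubsection{Regularization}

Let $\{ \chi_j \}$ be a smooth partition of unity in $\cO$, subordinate to small balls $B_j$. We may assume that the doubled balls $2B_j \Subset \cO$ form a locally finite family, and that on the union of all $2B_j$ containing a given point, $Z$ takes values in a compact convex subset of $\cU_M$.

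Let $\Psi_j$ be the convolution of $1_{2B_j} [Y,0]$ with the standard fundamental solution of $P(\partial)$. The derivatives of the latter up to order $11$ are locally integrable, so $\Psi_j \in C^{11}$. In $2B_j$ we have $P(\partial) \cL(\partial) \Psi_j = 0$, so $\cL(\partial) \Psi_j$ is smooth there. Consequently,
\[
\cB(\partial) (\chi_j \Psi_j) = \chi_j [Y,0] + C_j, \qquad C_j \in C_c(B_j),
\]
and $\cL(\partial) (\chi_j Z + C_j) = [0, \chi_j \sigma + V \cdot \nabla_{t,x} \chi_j]$. With the kernel from (\ref{w3}), put
\[
W_j = (\chi_j Z + C_j) * \eta_{\ell_j} - (\chi_j Z + C_j) - \big[ 0, \vc{k}_{\ell_j} * (V \cdot \nabla_{t,x} \chi_j) \big].
\]
Then
\begin{equation} \label{s1}
\cL(\partial) W_j = \big[ 0, (\chi_j \sigma) * \eta_{\ell_j} - \chi_j \sigma \big].
\end{equation}
The function $W_j + \chi_j Z$ is continuous. As $\ell_j \to 0$, we have $W_j \to 0$ in $L^1$ and $W_j + \chi_j Z - \chi_j (Z * \eta_{\ell_j}) \to 0$ uniformly. By local finiteness, the $\ell_j$ can therefore be chosen so small that $\tilde Z = Z + \sum_j W_j$ converges in $L^1$, is continuous in $\cO$, and takes values in $\cU_M$ there. By (\ref{s1}), every partial sum solves (\ref{w1}), (\ref{w2}) with the data $U_0$. Hence so does $\tilde Z$, and its entropy production $\tilde \sigma$ dominates each $(\chi_j \sigma) * \eta_{\ell_j}$. This proves (i), and shows that $\tilde \sigma \neq 0$ if $\sigma(\cO) > 0$.

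\subsubsection{Oscillations}

Two states $U_1$, $U_2$ with the same pressure can be joined by a contact discontinuity. Namely, if $0 \neq \zeta' \perp \vu_1 - \vu_2$ and $\zeta_0 = - \zeta' \cdot \vu_1$, then
\begin{equation} \label{s2}
Z(U_1) - Z(U_2) \in \ker \cL(\zeta).
\end{equation}
Let $Z_* \in \inte \co \cK_{M,q}$. Write it as a convex combination $\sum_{i=1}^{18} \lambda_i Z_i$ of points of $\cK_{M,q}$, with $\lambda_1$ the largest weight. Let $W$ be the longest of the vectors $\frac12 \lambda_i (Z_i - Z_1)$. Since $Z_* \pm 2W \in \co \cK_{M,q}$, we get
\begin{equation} \label{s3}
[Z_* - W, Z_* + W] \subset \cU_M, \qquad |W| \geq \tfrac{1}{34} \dist (Z_*, \cK_M).
\end{equation}
By (\ref{s2}), $W \in \ker \cL(\zeta)$ for some $\zeta \neq 0$. If $\chi$ is a cut-off function supported in a small ball and $z = (t,x)$, the fields
\begin{equation} \label{s4}
\cB(\partial) \left[ \frac{\chi(z) \cos (n \zeta \cdot z)}{n^{12} P(\zeta)} \, W \right] = \chi(z) \cos (n \zeta \cdot z) \, W + O(1/n)
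\end{equation}
are annihilated by $\cL(\partial)$ and tend weakly to zero.

Let $X_0$ be the set of all $\tilde Z + Z'$, with $Z' \in C_c^\infty(\cO)$ and $\cL(\partial) Z' = 0$, that map $\cO$ into $\cU_M$. Let $X$ be its weak closure in $H = L^2(e^{-t} \dx \dt)$. This is a compact metrizable space. Its elements solve (\ref{w1}), (\ref{w2}) with the data $U_0$ and the production $\tilde \sigma$, and equal $Z$ outside $\cO$.

Take $Z_* \in X_0$. By continuity, the vector $W$ chosen at a point of $\cO$ satisfies the inclusion in (\ref{s3}) in a neighborhood of that point. Using Vitali's theorem, and adding the waves (\ref{s4}) in finitely many disjoint balls, we find $Z_n \in X_0$ with
\begin{equation} \label{s5}
Z_n \to Z_* \mbox{ weakly}, \qquad \liminf_{n \to \infty} \| Z_n - Z_* \|_H \geq c \, \| \dist (Z_*, \cK_M) \|_H,
\end{equation}
where $c > 0$ is an absolute constant. The identity map from $X$ to $H$ with the norm topology is of the first Baire class, so its points of continuity are dense in $X$. Approximating such a point by elements of $X_0$, and applying (\ref{s5}) and a diagonal argument, we see that it takes values in $\cK_M$ a.e. It is thus of the form $Z(U)$ with $U$ a bounded entropy solution.

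Finally, small multiples of (\ref{s4}) show that the elements of $X$ have infinitely many different restrictions to $\cO'$. The same is then true of any dense subset of $X$. This proves (ii). \qed

\subsection{Proof of Proposition \ref{P2}}

We argue by duality. An affine function on $\R^{17}$ has the form
\[
\mathcal{A}(Z) = c_0 + c_1 \vr + \vc{c} \cdot \vm + \tn{C} : \tn{M} + \vc{a} \cdot \vc{F} - b_0 S - \vc{e} \cdot \vc{G}.
\]
For a state with pressure $q$, velocity $\vu$ and temperature $\theta$, we have $s = \frac52 \log \theta - \log q$, and
\begin{equation} \label{s6}
\frac{\mathcal{A}(Z(U))}{\vr} = f(\vu,\theta) \equiv \Phi(\vu) - \frac52 b(\vu) \log \theta + \theta B(\vu).
\end{equation}
Here
\[
b(\vu) = b_0 + \vc{e} \cdot \vu, \qquad B(\vu) = \beta + \frac52 \vc{a} \cdot \vu, \qquad \beta = \tr \tn{C} + \frac{c_0}{q},
\]
and $\Phi(\vu)$ is the sum of $\frac12 (\vc{a} \cdot \vu) |\vu|^2 + \tn{C} : \vu \otimes \vu$ and an affine function.

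\subsubsection{States with a definite reserve}

\begin{Lemma} \label{L1}
Let $\cV_q = \{ Z \ | \ \vr > 0, \ \tn{P} > q \tn{I}, \ S < \sS(\vr,q) \}$. For any compact set of pairs $[Z,q]$ with $q > 0$ and $Z \in \cV_q$, there is $M$ such that $Z \in \inte \co \cK_{M,q}$ for all these pairs.
\end{Lemma}

\begin{proof}
The linear map $Z \mapsto \lambda [Y, S - \vr \log \lambda, \vc{G} - \vm \log \lambda]$ sends $Z(\vr,\vu,p)$ to $Z(\lambda \vr, \vu, \lambda p)$, and $\cV_q$ to $\cV_{\lambda q}$. We may therefore suppose that $q$ is fixed.

Assume that $\mathcal{A} \geq 0$ on $\cK = \bigcup_M \cK_{M,q}$. Letting $\theta \to \infty$ and $\theta \to 0$ in (\ref{s6}), we get $B \geq 0$ and $b \geq 0$ on $\R^3$. Thus $\vc{a} = \vc{e} = 0$ and $b_0 \geq 0$. Letting $|\vu| \to \infty$, we get $\tn{C} \geq 0$. For $Z \in \cV_q$ it follows that
\[
\mathcal{A}(Z) = \mathcal{A} \big( Z(\vr, \vm/\vr, q) \big) + \tn{C} : (\tn{P} - q \tn{I}) + b_0 \big( \sS(\vr,q) - S \big) \geq 0.
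\]
So the open set $\cV_q$ lies in the closure of $\co \cK$, and hence in its interior. That interior is the increasing union of the open sets $\inte \co \cK_{M,q}$, and we conclude by compactness.
\end{proof}

Part (i) of the proposition follows by taking $q = \lambda_{\min}[\tn{P}] - \ep$ with $\ep$ small.

\subsubsection{Equalizing the pressure}

\begin{Lemma} \label{L2}
For every $M$ there is $L \geq M$ with the following property. If $Z = \sum_i \lambda_i Z(U_i)$ is a convex combination of points of $\cK_M$, and $q = \sum_i \lambda_i p_i$, then $Z \in \co \cK_{L,q} + \cD_L$.
\end{Lemma}

\begin{proof}
In this proof, constants depend only on $M$. The set $\co \cK_{L,q} + \cD_L$ is closed and convex. Suppose that $\mathcal{A} \geq 0$ on it; we must show that $\mathcal{A}(Z) \geq 0$. Testing with $\cD_L$ gives $b_0 \geq L (|\vc{a}| + |\vc{e}|)$. Adding to $\mathcal{A}$ an arbitrarily small multiple of $\max_{\cK_L} S - S$, and normalizing, we may assume
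\[
b_0 = 1, \qquad |\vc{a}| + |\vc{e}| \leq 1/L.
\]
We also know that $f(\vu,\theta) \geq 0$ for $|\vu| \leq L$ and $M/L \leq \theta \leq L/M$.

By the definition of $q$, it suffices to find a number $\mu$ such that
\begin{equation} \label{s7}
\mathcal{A}(Z(U)) - (\mu - c_0/q)(p - q) \geq 0 \quad \mbox{whenever } Z(U) \in \cK_M.
\end{equation}
For such $U$, let $y = p/q$, and let $\theta = \vt y^{-2/5}$ be the temperature of the state with the same $s$ and with pressure $q$. Both $y$ and $\theta$ lie in a compact subinterval of $(0,\infty)$ determined by $M$. The left-hand side of (\ref{s7}), divided by $\vr$, equals $f(\vu,\theta) + R$, where
\[
R = \theta \Big[ \big( B(\vu) - \tfrac52 \mu \big) (y^{2/5} - 1) + \mu \, \omega(y) \Big], \qquad \omega(y) = \tfrac32 y^{2/5} + y^{-3/5} - \tfrac52 \geq c (y-1)^2 .
\]
We distinguish three cases. A large constant $M_1$ is fixed in the first two, and $L$ is chosen afterwards.

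\emph{Case $\beta \leq 1/M_1$.} Take $\mu = 0$. Then $|R| \leq C_1 |\beta| + C/L$, while
\[
f(\vu,\theta) \geq f(\vu,\theta) - f(\vu,\theta + C_1) \geq c - C_1 \beta - C/L.
\]
Thus $f + R \geq c - 2C_1/M_1 - C/L > 0$.

\emph{Case $\beta \geq M_1$.} Take $\mu = \frac25 \beta$. Then $R \geq -C/L$, while $f(\vu,\theta) \geq f(\vu,\theta) - f(\vu,\theta/2) \geq c M_1 - C \geq 1$.

\emph{Case $1/M_1 < \beta < M_1$.} For $L$ large, $b$ and $B$ lie between two positive constants on the ball $|\vu| \leq M+1$. The minimum of $f$ in $\theta$ is attained at $\theta = 5b/(2B)$, which is in the range where $f \geq 0$. Hence
\[
\phi(\vu) \equiv \min_{\theta > 0} f(\vu,\theta) = \Phi + \frac52 b \log \frac{B}{b} + {\rm const} \cdot b \geq 0 \quad \mbox{for } |\vu| \leq M+1.
\]
Let $\vu_*$ minimize $\phi$ over $|\vu| \leq M$, and take $\mu = \frac25 B(\vu_*)$. Young's inequality gives $R \geq - C |\vc{a} \cdot (\vu - \vu_*)|^2$. We claim that
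\begin{equation} \label{s8}
\phi(\vu) \geq c \, |\vc{a} \cdot \vc{n}|^{4/3} r^2 \quad \mbox{if } \vu = \vu_* + r \vc{n}, \ r > 0, \ |\vc{n}| = 1, \ |\vu| \leq M.
\end{equation}
As $|\vc{a}| \leq 1/L$, this yields $f + R \geq 0$ for large $L$, and completes the proof.

To prove (\ref{s8}), regard $\phi$, $b$, $B$ as functions of $x \in [-1,r+1]$ along the line $\vu_* + x \vc{n}$. Write $\phi(r) = \delta r^2$, so that $0 \leq \phi(0) \leq \delta r^2$. The quantities $w = b' B - b B'$ and $\nu = |b'| + |B'|$ are constant, and $|w| \leq C \nu$. A direct computation gives
\[
\Big( b \log \frac{B}{b} \Big)'' = - \frac{w^2}{b B^2}, \qquad
\Big( \frac{1}{bB^2} \Big)'' = \frac{1}{bB^2} \Big[ \Big( \frac{b'}{b} + \frac{2B'}{B} \Big)^2 + \frac{b'^2}{b^2} + \frac{2B'^2}{B^2} \Big].
\]
Therefore
\begin{equation} \label{s9}
| \phi''' - 3 \vc{a} \cdot \vc{n} | \leq C w^2 \nu, \qquad \phi'''' \leq - c \, w^2 \nu^2 \quad \mbox{on } [-1,r+1].
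\end{equation}
Consider the fourth divided difference of $\phi$ at the nodes $-1, 0, r/2, r, r+1$. Its coefficients have the signs $+,-,+,-,+$. The three middle ones have size comparable to $r^{-2}$, and the outer ones are comparable to $1$. By (\ref{s9}), the divided difference is at most $-c w^2 \nu^2$. Thus
\[
w^2 \nu^2 + \phi(-1) + r^{-2} \phi(r/2) + \phi(r+1) \leq C r^{-2} \big( \phi(0) + \phi(r) \big) \leq C \delta,
\]
and all terms on the left are non-negative. It follows that the third divided difference at $-1,0,r/2,r$ is $O(\delta)$, so $|\phi'''| \leq C \delta$ at some point. Using (\ref{s9}) again, we obtain
\[
|\vc{a} \cdot \vc{n}| \leq C \delta + C w^2 \nu \leq C \delta + C (|w| \nu)^{3/2} \leq C (\delta + \delta^{3/4}).
\]
Since $|\vc{a}| \leq 1$, this is (\ref{s8}).
\end{proof}

We now prove part (ii). By Lemma \ref{L2}, the vector in question can be written as $Z^1 + D$, where $Z^1 \in \co \cK_{L,q}$, $1/M \leq q \leq M$, and $D \in \cD_L$ with $0 < h \leq \overline{h}$. The constant $\overline{h}$ depends only on $M$. In each of the states that make up $Z^1$, lower the pressure to $q' = q e^{-h/(3L)}$, keeping $\vr$ and $\vu$ fixed. Let $Z^2$ be the resulting convex combination. By Jensen's inequality, its components satisfy $\tn{P} \geq q' \tn{I}$ and $S \leq \sS(\vr,q')$. Moreover,
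\[
Z^1 + D - Z^2 = \Big[ 0,\ 0,\ (q - q') \tn{I},\ O(h),\ \Big( \frac{\vr}{2L} - 1 \Big) h,\ O(h) \Big].
\]
Since $\vr \leq L$ and $ch \leq q - q' \leq Ch$, the vector $Z^3 = Z^2 + (\overline{h}/h) (Z^1 + D - Z^2)$ lies in $\cV_{q'}$. Furthermore, $[Z^3,q']$ stays in a compact set as in Lemma \ref{L1}, which depends only on $M$. Thus $Z^3 \in \inte \co \cK_{M',q'}$ for some $M'$ depending only on $M$, and we may assume $Z^2 \in \co \cK_{M',q'}$. Finally,
\[
Z^1 + D = (1 - h/\overline{h}) Z^2 + (h/\overline{h}) Z^3 \in \inte \co \cK_{M',q'}.
\]
This proves Proposition \ref{P2}. \qed

\subsection{Proof of Proposition \ref{P3}}

\subsubsection{Free transport with finitely many collisions}

We use a variant of the transport-collapse method of Brenier \cite{Br}. Note that positivity and $\cS$ involve only the components $[\vr,\vm,\tn{M}]$ of $Y$.

\begin{Lemma} \label{L3}
Let $Y_*$ be continuous and positive on $\Omega$, and let $\delta_0 > 0$. There is an a.e. positive $Y = [\vr,\vm,\tn{M}] \in L^\infty(0,\infty;L^1(\Omega))$ that solves the first two equations of (\ref{w1}) with the initial values $\vr_*$, $\vm_*$, and satisfies, for all $t \geq 0$,
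\[
\int_\Omega \tr \tn{M} \dx = \int_\Omega \tr \tn{M}_* \dx, \qquad \int_\Omega \cS(Y) \dx \geq \int_\Omega \cS(Y_*) \dx - \delta_0 .
\]
\end{Lemma}

\begin{proof}
We take $Y = \int_{\R^3} [1, \vc{v}, \vc{v} \otimes \vc{v}] f \dd \vc{v}$ for a suitable $f(t,x,\vc{v}) > 0$. Put $p_a = \frac13 \tr \tn{P}$, $p_g = (\det \tn{P})^{1/3}$, and $I(t) = \int_\Omega \sS(\vr,p_a) \dx$. Gaussians maximize entropy for given second moments, so
\begin{equation} \label{s10}
- \int_{\R^3} f \log f \dd \vc{v} - \frac32 \log (2\pi e) \, \vr \leq \sS(\vr,p_g) \leq \sS(\vr,p_a),
\end{equation}
with equalities for Maxwellians.

Fix $\delta \in (0,1)$. At $t_0 = 0$, let $f$ be the Maxwellian with the density, momentum and energy of $Y_*$. Given a Maxwellian at time $t_k$, solve $\partial_t f + \vc{v} \cdot \Grad f = 0$ until
\[
t_{k+1} = \inf \{ t > t_k \ | \ I(t) \geq I(t_k) + \delta \}.
\]
If $t_{k+1} < \infty$, replace $f(t_{k+1})$ by the Maxwellian with the same $\vr, \vm, E$.

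Free transport is continuous in $L^1((1+|\vc{v}|^2) \dx \dd \vc{v})$, and $\sS(\vr,p_a) \leq 1 + E$. Thus $I$ is bounded above and, by Fatou's lemma, upper semi-continuous. Hence $t_{k+1} > t_k$ and $I(t_{k+1}) \geq I(t_k) + \delta$, so that $t_{k+1} = \infty$ after finitely many steps. The two equations and the conservation of total energy clearly hold.

Free transport preserves $\iint f \log f$. Therefore (\ref{s10}) gives
\[
I(t_k) \leq \int_\Omega \sS(\vr,p_g) \dx \leq I(t) < I(t_k) + \delta \quad \mbox{for } t_k \leq t < t_{k+1}.
\]
In particular, $\int_\Omega \vr \, l \dx \leq \delta$, where $l = \log (p_a/p_g)$. For every positive definite matrix we have $\log (p_g / \lambda_{\min}[\tn{P}]) \leq C (\sqrt{l} + l)$, because $\log ( \frac13 \sum e^{x_i} ) \geq c \min \{ |x|^2, |x| \}$ on the plane $\sum x_i = 0$. Consequently, $\int_\Omega \cS(Y) \dx \geq I(0) - C \sqrt{\delta}$. As $I(0) \geq \int_\Omega \cS(Y_*) \dx$, it remains to take $\delta$ small.
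\end{proof}

\subsubsection{Gluing}

By Proposition \ref{P1}(i), we may assume that $Z$ is continuous in $\cO$. Choose $T_0 < t_1 < t_2 < t_3 < T_1$ and $c > 0$ such that $\cS(Y) - S \geq 2c$ in $[t_1,t_3] \times \Omega$, and such that $\int_\Omega \cS(Y) \dx$ oscillates by at most $c/8$ on $[t_1,t_3]$. For $t > t_3$, replace $[\vr,\vm,\tn{M}]$ by the field of Lemma \ref{L3} that starts from $Y(t_3)$, with $\delta_0 = c/8$. Let $\overline{U}$ be the constant state with the same total mass, momentum and energy, and put
\[
Y^\ep = (1 - \ep) \, Y * \eta_\ep + \ep \, Y(\overline{U}) \quad \mbox{for } t \geq t_1.
\]
For the moment, the component $\vc{F}^\ep$ is defined only for $t \leq t_2$. The other components have bounded derivatives in $[t_1,\infty) \times \Omega$, and range in a compact set of positive values. As $\ep \to 0$, we have $Y^\ep \to Y$ uniformly in $[t_1,t_2] \times \Omega$. Together with Jensen's inequality, this gives, for small $\ep$,
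\begin{equation} \label{s11}
g(t) \equiv \int_\Omega \cS(Y^\ep(t)) \dx - \int_\Omega \cS(Y^\ep(t_2)) \dx + c \geq \frac{c}{2} \quad \mbox{for all } t \geq t_2 .
\end{equation}

On $[t_1,t_2]$ we pass from $Y$ to $Y^\ep$, leaving $V$ unchanged. Let $\hat Y = Y^\ep - Y$; its components $\hat \vr$, $\hat \vm$, $\hat E$ have zero spatial mean. Let $\chi(t)$ be smooth, equal to $0$ near $t_1$ and to $1$ near $t_2$. Let $\mathcal{R}$ be the operator of order $-1$ from \cite{DS3}, which maps a vector field $\vc{f}$ with zero mean to a symmetric traceless tensor with $\Div \mathcal{R} \vc{f} = \vc{f}$. With $\vc{w} = \chi' \Grad \Delta^{-1} \hat \vr$, the field
\[
Y + \chi \hat Y - \big[ 0, \ \vc{w}, \ \mathcal{R} (\chi' \hat \vm - \partial_t \vc{w}), \ \chi' \Grad \Delta^{-1} \hat E \big]
\]
solves (\ref{w1}). It tends to $Y$ uniformly as $\ep \to 0$, since $\partial_t \hat \vr = - \Div \hat \vm$ and operators of order $-1$ map $L^4(\Omega)$ to $L^\infty(\Omega)$. Fix $\ep$ so small that this field, together with $V$, satisfies $\cS - S \geq c$.

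For $t > t_2$ we use $[\vr^\ep,\vm^\ep,\tn{M}^\ep]$ and set
\[
\vc{F} = - \Grad \Delta^{-1} \partial_t E^\ep, \qquad S = \cS(Y^\ep) - g(t), \qquad \vc{G} = - \Grad \Delta^{-1} \partial_t S.
\]
The functions $E^\ep$ and $S$ are globally Lipschitz, with constant spatial means. So the fluxes are well defined and bounded. The entropy $S$ can only jump upwards at $t_2$, hence (\ref{w1}), (\ref{w2}) hold for all times. By (\ref{s11}), the new field takes values in a compact subset of $\cV$ for $t \geq t_1$. Since $\cV$ is convex, Proposition \ref{P2}(i) shows that it is a subsolution. \qed

\section{Piecewise smooth initial data}
\label{d}

Let $\Sigma \subset \Omega$ be a non-empty finite union of smoothly embedded closed triangles $\Sigma_k$, and let $\Gamma$ be the union of their edges. We assume that the triangles meet without cusps:
\begin{equation} \label{d1}
\dist (y, \Sigma_l) \geq c \, \dist (y,\Gamma) \quad \mbox{for } y \in \Sigma_k, \ l \neq k.
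\end{equation}
Smooth closed surfaces and unions of faces of polyhedra are of this form. We call $U_0$ \emph{piecewise smooth with jump set $\Sigma$} if:
\begin{itemize}
\item $U_0$ is smooth in $\Omega \setminus \Sigma$, it is bounded there together with each of its derivatives, and $\inf \vr_0 > 0$, $\inf p_0 > 0$;
\item its one-sided limits satisfy $\inf_{y \in \Sigma \setminus \Gamma} |U^+(y) - U^-(y)| > 0$.
\end{itemize}

\begin{Theorem} \label{T2}
Let $U_0$ be piecewise smooth with jump set $\Sigma$. Then the Euler system (\ref{i1}--\ref{i5}) has infinitely many bounded entropy solutions on $[0,\infty)$ with the initial data $U_0$. For any given $T > 0$, they may be chosen pairwise different in $(0,T) \times \Omega$.
\end{Theorem}

\begin{Remark}
The jumps need not satisfy any Rankine--Hugoniot, stability or compatibility condition, and may be so large that the standard Riemann solution contains vacuum. For fixed $\Sigma$, the hypotheses are stable under uniformly small piecewise smooth perturbations. They hold for every non-constant datum that is constant on the cells of a polyhedral partition, and so for any multidimensional Riemann configuration placed in a periodic cell.
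\end{Remark}

In view of Proposition \ref{P1}(ii) and Theorem \ref{T1}, it suffices to construct, for each small $T > 0$, a subsolution on $[0,T)$ with the data $U_0$ and with $\sigma(\cO) > 0$.

\subsection{Solutions of the linear system}

We use two families of solutions of (\ref{w1}). First, for a symmetric traceless tensor field $\tn{A}$ and a vector field $\vc{a}$, we set
\begin{equation} \label{d2}
\cY[\tn{A},\vc{a}] = \big[ \Div \Div \tn{N}, \ - \partial_t \Div \tn{N}, \ \partial_t^2 \tn{N}, \ \partial_t^3 \vc{a} \big], \qquad \tn{N} = \tn{A} - \tfrac23 (\Div \vc{a}) \tn{I}.
\end{equation}

Second, let $\kappa \in C_c^\infty(\R^3)$ be a radial probability density with covariance $\tn{I}$ that is positive on a large ball. Put $f_U(\vc{v}) = \vr \vt^{-3/2} \kappa \big( (\vc{v} - \vu)/\sqrt{\vt} \big)$. We can arrange that $f_U \geq c > 0$ for $|\vc{v}| \leq 1$ and $f_U = 0$ for $|\vc{v}| \geq K_0$, uniformly for $U$ in a neighborhood of the closure of the range of $U_0$. The \emph{free flow}
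\begin{equation} \label{d3}
Y^f(t,x) = \int_{\R^3} \big[ 1, \vc{v}, \vc{v} \otimes \vc{v}, \tfrac12 |\vc{v}|^2 \vc{v} \big] \, f_{U_0(x - t \vc{v})}(\vc{v}) \dd \vc{v}
\end{equation}
solves (\ref{w1}), equals $Y(U_0)$ at $t = 0$, and ranges in a compact set of positive values. Taking $x - t\vc{v}$ as the variable of integration, we see that it is smooth for $t > 0$, with $|\nabla_{t,x} Y^f| \leq C/t$.

\subsection{Planar jumps}

Let $r = [U^-,U^+,\vc{n}]$ stand for the datum that equals $U^\pm$ for $\pm x \cdot \vc{n} > 0$. Its free flow is a smooth function $Y^f_r(\xi)$ of $\xi = x \cdot \vc{n}/t$ and of $r$. For a positive $Y(\xi)$ that equals $Y(U^\pm)$ near $\pm \infty$, we define the \emph{entropy gain}
\[
\cG(Y) = \int_{\R} \big( \cS(Y) - S^{{\rm sign}\, \xi} \big) \dd \xi + (\vc{G}^+ - \vc{G}^-) \cdot \vc{n}, \qquad [S^\pm,\vc{G}^\pm] = V(U^\pm).
\]
This is a concave functional. The next lemma says that every jump can produce entropy.

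\begin{Lemma} \label{L4}
If $U^- \neq U^+$, there are $\tn{A}, \vc{a} \in C_c^\infty(\R)$, with $\tn{A}$ symmetric and traceless, such that
\[
Y_r(\xi) = Y^f_r(\xi) + \cY \big[ t^2 \tn{A}(\xi), t^3 \vc{a}(\xi) \big]
\]
is positive and $\cG(Y_r) > 0$.
\end{Lemma}

\begin{proof}
We may take $\vc{n} = \vc{e}_1$, and we ignore the component $\vc{F}$. Call $Y = [\vr,\vm,\tn{M}](\xi)$ a \emph{profile} if it ranges in a compact set of positive values, equals $Y(U^\pm)$ near $\pm \infty$, and satisfies
\[
\xi \vr' = m_1', \qquad \xi \vm' = (\tn{M} \vc{e}_1)'
\]
in the sense of distributions. Its \emph{energy excess} is $\cE(Y) = \int_\R (E - E^{{\rm sign}\,\xi}) \dd \xi + F_1^+ - F_1^-$. The free flow is a profile with $\cE = 0$. For a symmetric $\tn{N} \in C_c^\infty(\R)$, put
\[
W[\tn{N}] = \big[ N_{11}'', \ (\xi \tn{N}'' - \tn{N}') \vc{e}_1, \ 2 \tn{N} - 2 \xi \tn{N}' + \xi^2 \tn{N}'' \big].
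\]
Then $\cE(Y^f_r + W[\tn{N}]) = 3 \int \tr \tn{N}$. If this vanishes, $W[\tn{N}]$ is a perturbation of the required form: take for $\tn{A}$ the traceless part of $\tn{N}$, and $\vc{a} = - \frac12 \vc{e}_1 \int_{-\infty}^\xi \tr \tn{N}$. So we need a profile $Y_r^f + W[\tn{N}]$ with $\cE = 0$ and $\cG > 0$.

\emph{Step 1: heat reservoirs.} Let $\nu \in C_c^\infty(1,2)$ and $\tn{N} = L^{-1} \nu(\pm \xi/L) \tn{I}$, with $L$ large. The third component of $W[\tn{N}]$ is isotropic and $O(L^{-1})$, while the first two are $O(L^{-2})$. Moreover, $\partial_p \sS = 3/(2\vt)$. Adding $W[\tn{N}]$ to a given profile therefore changes $\cE$ by $Q = 9 \int \nu$, and $\cG$ by $Q/\vt^\pm + O(1/L)$. The number $Q$ is arbitrary.

If $\vt^+ \neq \vt^-$, we move a large amount of heat from the hot side to the cold one, and the proof is finished. If $\vt^+ = \vt^- = \vt_*$, one reservoir removes the energy excess, and it is enough to achieve
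\begin{equation} \label{d4}
\vt_* \cG - \cE > 0.
\end{equation}

\emph{Step 2: a profile satisfying (\ref{d4}).} The Riemann problem for the isothermal system, $p = \vt_* \vr$, has an entropy solution without vacuum for all data; see Nishida \cite{Ni}. The tangential velocity is transported, and jumps at a contact discontinuity. This solution is a profile. For it, $\vt_* \cG - \cE$ is the rate of dissipation of the free energy
\[
E - \vt_* \vr s = \tfrac12 \vr |\vu|^2 + \vt_* \vr \log \vr + \tfrac32 \vr (\vt - \vt_* \log \vt),
\]
which at $\vt = \vt_*$ is the usual convex entropy of the isothermal system. The rate is positive if there is a shock. Otherwise it is zero, and we perturb the solution.

Suppose that there is a rarefaction fan. In it, $u_1 = \xi \pm \sqrt{\vt_*}$, $\log \vr$ is affine in $\xi$, and $u_2$, $u_3$ are constant. Take a smooth $A$ supported inside the fan, and add $\ep [A'', \xi A'' - A', 2A - 2\xi A' + \xi^2 A'']$ to $[\vr,m_1,M_{11}]$. Define the remaining components so that $u_2$, $u_3$ are unchanged and $\tn{P}$ is isotropic. This gives a profile. Since $\vt - \vt_* \log \vt$ is stationary at $\vt_*$, the derivative of $\cE - \vt_* \cG$ at $\ep = 0$ is
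\[
\int \Big( \big( \vt_* \log \vr - \tfrac12 u_1^2 \big) A'' + u_1 (\xi A'' - A') \Big) \dd \xi = 2 \int A \dd \xi.
\]
We obtain (\ref{d4}) by taking $\int A < 0$ and $\ep > 0$ small.

In the remaining case, $\vr$ and $u_1$ are constant, and $\vu$ jumps at $\xi = u_1$. Take a smooth compactly supported $\vc{b}(\xi) \perp \vc{e}_1$. Add $-\ep \vc{b}'$ to $\vm$ and $\ep (\vc{b} - \xi \vc{b}')$ to $\tn{M} \vc{e}_1$, keeping $P_{ij}$ unchanged for $i,j \geq 2$. Then
\[
\cE = \ep \, \vc{b}(u_1) \cdot (\vu^+ - \vu^-) + O(\ep^2), \qquad \cG \geq - C \ep \int | \vc{b} - (\xi - u_1) \vc{b}' | \dd \xi,
\]
with $C$ independent of $\vc{b}$. Fix $\vc{b}(u_1) = \vu^- - \vu^+$. The last integral becomes arbitrarily small when $\vc{b}$ is rescaled to a short interval about $u_1$. Thus (\ref{d4}) holds again for small $\ep$.

\emph{Step 3: smoothing.} Let $Y$ be the profile from Step 2, and let $\hat Y = Y - Y^f_r$. For $i,j \geq 2$, consider the compactly supported functions
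\[
A = \tfrac12 ( \hat M_{11} - 2 \xi \hat m_1 + \xi^2 \hat \vr ), \qquad b_i = \hat M_{1i} - \xi \hat m_i, \qquad C_{ij} = \hat M_{ij}.
\]
The profile equations give
\[
\hat \vr = A'', \quad \hat m_1 = \xi A'' - A', \quad \hat M_{11} = 2A - 2\xi A' + \xi^2 A'', \quad \hat m_i = - b_i', \quad \hat M_{1i} = b_i - \xi b_i'.
\]
Mollify $A$, $b_i$, $C_{ij}$ in these formulas. The resulting field differs from $Y * \eta_\ell$ by $o(1)$, uniformly as $\ell \to 0$. For small $\ell$, it is thus a smooth profile satisfying (\ref{d4}). This property survives perturbations that are small in $C^1$ for $b_i$, small in $C^0$ for $C_{ij}$, and supported in a fixed interval $I = (-L,L)$.

The field $W[\tn{N}]$ corresponds to
\[
A = N_{11}, \qquad b_i = (2 - \xi \partial_\xi) N_{1i}, \qquad C_{ij} = (1 - \xi \partial_\xi)(2 - \xi \partial_\xi) N_{ij}.
\]
It remains to show that $(k - \xi \partial_\xi) C_c^\infty(I)$ is dense in $C_c^\infty(I)$ for the $C^{k-1}$ norm, $k = 1,2$. If a bounded functional $\mathcal{T}$ annihilates this space, then differentiation in $\lambda$ shows that $\mathcal{T}[\varphi] = \lambda^k \mathcal{T}[\varphi(\cdot/\lambda)]$ for $0 < \lambda \leq 1$. The right-hand side is $O(\lambda)$, so $\mathcal{T} = 0$. The Hahn--Banach theorem completes the proof.
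\end{proof}

Orient each $\Sigma_k$ by a normal $\vc{n}$, and put $r(y) = [U^-(y),U^+(y),\vc{n}(y)]$ for $y \in \Sigma \setminus \Gamma$. These parameters lie in a compact set on which $U^- \neq U^+$. The potentials given by Lemma \ref{L4} for one value of $r$ also serve for nearby values. Positivity is a convex condition and $\cG$ is concave. A partition of unity in $r$ therefore yields potentials $\tn{A}_r$, $\vc{a}_r$ that depend smoothly on $r$, are supported in $|\xi| < K_1$, and satisfy
\begin{equation} \label{d5}
Y_r \mbox{ is uniformly positive}, \qquad \cG(Y_r) \geq c > 0.
\end{equation}

\subsection{Construction of a subsolution}

Write $d = \dist(\cdot,\Sigma)$ and $d_\Gamma = \dist(\cdot,\Gamma)$. Using a regularized distance, we find for each $R \geq 1$ a smooth function $0 \leq \chi_R(t,x) \leq 1$ that vanishes for $d \leq Rt$ and equals $1$ for $d \geq 2Rt$. It satisfies $|\nabla_{t,x}^j \chi_R| \leq C_j t^{-j}$, uniformly in $R$. Let $\chi^\Gamma_R$ be the analogous function for $d_\Gamma$. The time $T$ will be chosen last.

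\subsubsection{Mass, momentum and energy}

On every small ball not meeting $\Sigma$, the datum extends to $\Omega$ with uniform bounds on any fixed number of derivatives. We apply local existence and finite speed of propagation for classical solutions, see \cite{Ma2}. After increasing $K_0$, we get a classical solution $U^c$ in $\{ d > K_0 t, \ 0 \leq t < T \}$ with bounded derivatives up to order ten. We may assume $K_1 \geq 4K_0$.

In this region, $\hat Y = Y(U^c) - Y^f$ has bounded derivatives, solves (\ref{w1}), and vanishes at $t = 0$. Integrating in time from $0$, define $\tn{A}^c$ as the second primitive of the traceless part of $\hat{\tn{M}}$, and $\vc{a}^c$ as the third primitive of $\hat{\vc{F}}$. Then (\ref{w1}) gives $\hat Y = \cY[\tn{A}^c,\vc{a}^c]$, and the potentials vanish at $t = 0$ to orders $3$ and $4$, respectively. Hence
\[
Y^0 = Y^f + \cY \big[ \chi_{2K_0} \tn{A}^c, \chi_{2K_0} \vc{a}^c \big]
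\]
solves (\ref{w1}), equals $Y(U^c)$ for $d \geq K_1 t$, and satisfies $|Y^0 - Y^f| + t |\nabla_{t,x} (Y^0 - Y^f)| \leq Ct$.

We now insert the planar profiles. They have to be switched off slowly near the edges, so we use
\[
\chi = \frac1J \sum_{j=J}^{2J-1} \chi^\Gamma_{4^j}, \qquad |\nabla^i_{t,x} \chi| \leq \frac{C_i}{J t^i} \quad \mbox{for } i \geq 1.
\]
For $J$ large and $T$ small, (\ref{d1}) shows that a point with $d \leq K_1 t$ and $d_\Gamma \geq 4^J t$ is uniquely written as $x = y + t \xi \vc{n}(y)$, with $y \in \Sigma \setminus \Gamma$ and $|\xi| \leq K_1$. Moreover, the ball of radius $2K_1 t$ about $y$ meets no edge and no other triangle. Set
\[
Y = Y^0 + \cY \big[ \chi t^2 \tn{A}_{r(y)}(\xi), \ \chi t^3 \vc{a}_{r(y)}(\xi) \big],
\]
the potentials being zero at all other points. On the ball just mentioned, $U_0$ differs from the planar datum $r(y)$ by $O(t)$ in the mean. So (\ref{d2}) and (\ref{d3}) give
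\begin{equation} \label{d6}
Y = (1 - \chi) Y^f_{r(y)}(\xi) + \chi Y_{r(y)}(\xi) + O(1/J) + O(t).
\end{equation}
Where $\chi \equiv 1$, they give more precisely
\begin{equation} \label{d7}
Y = Y_{r(y)}(\xi) + O(t), \qquad t \nabla_{t,x} Y = Y_{r(y)}'(\xi) \otimes [-\xi, \vc{n}(y)] + O(t).
\end{equation}
We fix $J$ large. By (\ref{d5}) and (\ref{d6}), for small $T$ the field $Y$ ranges in a fixed compact set of positive values. It solves (\ref{w1}), equals $Y(U^c)$ for $d \geq K_1 t$, and satisfies $|\nabla_{t,x} Y| \leq C/t$.

\subsubsection{Entropy}

As $\cS$ is not differentiable, we approximate it by the smooth functions
\[
\cS_k(Y) = \sS \Big( \vr, \big( \tfrac13 \tr \tn{P}^{-k} \big)^{-1/k} \Big), \qquad k = 1,2,\dots
\]
They equal $\cS$ when $\tn{P}$ is isotropic. On compact sets of positive values they are Lipschitz uniformly in $k$, and $\cS \leq \cS_k \leq \cS + C/k$. Put
\[
V^0 = \cS_k(Y) \, [1, \vm/\vr], \qquad w = \DIV V^0 .
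\]
The classical solution conserves entropy, so $w = 0$ for $d > K_1 t$. Everywhere, $|w| \leq C/t$ with $C$ independent of $k$. By (\ref{d7}) and (\ref{d5}), for $y \in \Sigma$ with $d_\Gamma(y) \geq 2 \cdot 16^J t$,
\begin{equation} \label{d8}
\int_{-K_1 t}^{K_1 t} w \big( t, y + z \vc{n}(y) \big) \dd z \geq \cG(Y_{r(y)}) - C_k t \geq \frac{c}{2},
\end{equation}
provided $T$ is small depending on $k$.

Thus entropy is produced on average, though not pointwise. We mollify $w$ in space at the scale $\Lambda t$, where $\Lambda > K_1$ is large and $\Lambda T$ is small. Three errors arise when (\ref{d8}) is inserted in the convolution. They come from the variation of the kernel across the layer $d \leq K_1 t$, from the Jacobian of the normal coordinates, and from the set $d_\Gamma \leq Ct$, which has volume $O(\Lambda t^3)$ in a ball of radius $\Lambda t$. Each of them is $O(\Lambda^{-2} t^{-1})$. On the other hand, a ball of radius $\Lambda t/4$ centered on $\Sigma$ contains a part of $\Sigma$ of area at least $c \Lambda^2 t^2$. Writing $\alpha = d/(\Lambda t)$, we obtain
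\begin{equation} \label{d9}
w * \eta_{\Lambda t} \geq \frac1t \Big( \frac{c_1}{\Lambda} 1_{\{ \alpha < 1/4 \}} - \frac{C_1}{\Lambda^2} 1_{\{ \alpha < 2 \}} \Big),
\end{equation}
with $c_1$, $C_1$ independent of $\Lambda$ and $k$.

It remains to carry part of this production outwards. Let
\[
g(\alpha) = \frac{16}{\max \{ \alpha, 1/4 \}^3} - 1, \qquad [h,\vc{J}] = 1_{\{ \alpha < 2 \}} \Big[ 1, \ \frac{g(\alpha)}{t} \Grad \frac{d^2}{2} \Big].
\]
This field is bounded. We have $|\Grad d| = 1$ a.e., and $\Delta (d^2/2) \leq 3$ because $d^2 - |x|^2$ is locally concave. Therefore
\begin{equation} \label{d10}
\partial_t h + \Div \vc{J} \leq \frac{\alpha g' + 3g}{t} \, 1_{\{ \alpha < 2 \}} = \frac1t \Big( 3072 \cdot 1_{\{ \alpha < 1/4 \}} - 3 \cdot 1_{\{ \alpha < 2 \}} \Big).
\end{equation}
To justify this at the front $\alpha = 2$, approximate the indicator from below by a smooth non-increasing function $H(\alpha)$. The additional term is $t^{-1} \alpha H'(\alpha) (g - 1) \leq 0$, since $g \geq 1$ on $[0,2]$.

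Now set $\ep = c_1/(3072 \Lambda)$, and fix $\Lambda$ so large that $C_1/\Lambda^2 \leq 2 \ep$. Next fix $k$ so large that $\cS_k(Y) \leq \cS(Y) + \ep/2$. Finally, let $T$ be small enough for all the preceding steps. With the spatial kernel from (\ref{w3}), define
\[
V = V^0 + [0, \vc{k}_{\Lambda t} * w] - \ep [h,\vc{J}], \qquad \cO = \{ d < 2 \Lambda t, \ 0 < t < T \}.
\]
The field $Z = [Y,V]$ is bounded and equals $Z(U^c)$ outside $\cO$. In particular, $Z(t) \to Z(U_0)$ in $L^1(\Omega)$ as $t \to 0$. By (\ref{d9}) and (\ref{d10}),
\[
\sigma = w * \eta_{\Lambda t} - \ep (\partial_t h + \Div \vc{J}) \geq \frac{\ep}{t} \, 1_{\cO}.
\]
In $\cO$ we have $S \leq \cS(Y) - \ep/2$, so $Z$ takes values there in a compact convex subset of $\cV$. By Proposition \ref{P2}(i), $Z$ is a subsolution with the data $U_0$, and $\sigma(\cO) > 0$. Theorem \ref{T2} is proved. \qed

\section{Concluding remarks}
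\label{c}

\begin{itemize}

\item
Some restriction on the data must be expected in the class of bounded solutions. A smooth flow can implode, see \cite{MRRS}, \cite{BCG}, and by weak-strong uniqueness a bounded entropy solution has to follow it. By Theorem \ref{T1}, global existence can fail only for data whose local bounded entropy solutions, if there are any, all conserve entropy.

\item
For smooth data that form a shock, Theorem \ref{T1} reduces global existence to the construction of the shock for an arbitrarily short time. We do not solve that local problem here.

\item
Admissibility means the single inequality (\ref{i4}), which is the form of the Second law inherited from a heat conducting gas. We do not claim the renormalized entropy inequalities, or the minimum principle for $s$ that follows from them \cite{Ta}. Theorem \ref{T2} includes data that generate planar rarefaction waves, whose uniqueness was proved in \cite{FKV} under that stronger condition.

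\item
The restriction to a monoatomic gas, made also in \cite{CFK}, is essential for our proof. The identity $E = \frac12 \tr \tn{M}$ allows heat to be exchanged for isotropic velocity fluctuations without any effect on the mean flow. Other adiabatic exponents are not covered. Neither is the Euler--Fourier system itself, because the temperature of our solutions oscillates.

\end{itemize}

\end{document}
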